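# Chromatic polynomials and polynomial invariants of combinatorial twisted bialgebras, up to linear factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every combinatorial twisted bialgebra (CTB) has a universal polynomial invariant, which for graphs is the chromatic polynomial. We determine the polynomials that arise in this way, up to a scalar and factors $T-k$ with $k\in\mathbb N$.

The main case is that of graphs, where the question goes back to Read and Wilf. For a monic $f\in\mathbb Z[T]$, we prove that $f(T)\,\big(T(T-1)\cdots(T-n+1)\big)^n$ is a chromatic polynomial for all large $n$ if, and only if, $f$ has no root in $(-\infty,0)\cup(0,1)\cup(1,32/27]$. Thus the entire multiset of non-integer roots of a chromatic polynomial can be prescribed. In particular, every finite Galois extension of $\mathbb Q$ is the splitting field of a chromatic polynomial. For non-degenerate cocommutative CTBs the only constraint is integrality, and for general CTBs there is none.

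**AMS classification.** 05C31, 16T30, 05C15, 11R32, 13J30.

## Introduction

### Polynomial invariants

A CTB is a connected bialgebra in species with a basis whose elements are sent by products and coproducts to basis elements or to zero. Foissy [Fo] attaches a polynomial $\phi_+^{\mathcal B}(b)$ to each element $b$ of a CTB $\mathcal B$. This construction contains the chromatic polynomials of graphs and hypergraphs and the strict order polynomials of posets.

He proves that finitely many polynomials occur in each degree, and lists them up to degree $3$. For non-degenerate cocommutative CTBs, he shows that they are chromatic polynomials of hypergraphs. If, moreover, all invariants of $\mathcal B$ have coefficients of alternating signs, they are chromatic polynomials of graphs. This leaves the question of which polynomials each of these three classes produces.

### Which polynomials are chromatic?

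For the third class, this is a problem of Read [Re] and Wilf [Wi]. A chromatic polynomial is monic, has integer coefficients and, by Jackson's theorem [Ja1], has no root in
$$J=(-\infty,0)\cup(0,1)\cup(1,32/27].$$
Chromatic roots are dense in $[32/27,\infty)$ by Thomassen [Th], and in $\mathbb C$ by Sokal [So].

Cameron and Morgan [CM] studied graphs whose chromatic polynomial consists of linear factors and one "interesting" factor. They realized every irreducible monic quadratic as such a factor, up to an integer translation, and Bohn [Bo] did the same for cubics. Morgan [Mo] studied the Galois groups that appear.

### Main results

Call a polynomial *split* if it is a product of factors $T-k$ with $k\in\mathbb N$, and put $(T)_n=T(T-1)\cdots(T-n+1)$. We determine the interesting factors in every degree, with no translation.

**Theorem A.** *Let $f\in\mathbb Z[T]$ be monic. The following assertions are equivalent:*

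1. *$f$ has no root in $J$.*
2. *There is a split polynomial $D$ such that $Df$ is the chromatic polynomial of a graph.*
3. *For all large $n$, $(T)_n^{\,n}f$ is the chromatic polynomial of a graph.*

The point is the control of the cofactor. Asking that $f$ divide a chromatic polynomial imposes $\deg f$ equations on a graph of arbitrary size, whereas assertion 3 prescribes every coefficient. This control gives the following consequence.

**Corollary B.** *Every finite Galois extension of $\mathbb Q$ is the splitting field of a chromatic polynomial. Hence a finite group is the Galois group of a chromatic polynomial if, and only if, it is a Galois group over $\mathbb Q$.*

Say that a monic $f\in\mathbb Q[T]$ *occurs* in a class of CTBs if some invariant $\phi_+^{\mathcal B}(b)$ from this class equals $cDf$, with $c\in\mathbb Q^\times$ and $D$ split.

**Theorem C.** *Let $f\in\mathbb Q[T]$ be monic.*

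1. *$f$ occurs in the class of all CTBs.*
2. *$f$ occurs in the class of non-degenerate cocommutative CTBs if, and only if, $f\in\mathbb Z[T]$.*
3. *$f$ occurs in the class of non-degenerate cocommutative CTBs with the alternating sign condition if, and only if, $f\in\mathbb Z[T]$ and $f$ has no root in $J$.*

### Method

As in [CM, Bo], we attach small graphs to a large clique. A two-terminal graph acts through a rational function, its *weight*, and leaves its denominator in the chromatic polynomial. We therefore allow only split denominators. This excludes most of the series-parallel graphs used in [Ja1, Th, So].

Section 1 shows how to add weights. In Section 2, the cone generated by the weights gives an Archimedean semiring. Krivine's theorem then proves Theorem A with $32/27$ replaced by a threshold $t\le 3/2$. Section 3 gives a quantitative, integral form of this positivity. In Section 4 we use it to cancel the denominator of a series-parallel graph exactly, which forces $t\le32/27$. Section 5 contains the consequences.

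## Notations

1. $\mathbb N=\{0,1,\dots\}$. Graphs are finite and simple, and $P_G$ is the chromatic polynomial of $G$. A split polynomial is *2-split* if its roots are all $\ge2$.
2. For $k\ge2$, $s_k=1/(T-k)$. We put $s=s_4$ and $e=1+s$.
3. $\Lambda=\mathbb R[s_k\mid k\ge2]$ and $\Lambda_{\mathbb Z}=\mathbb Z[s_k\mid k\ge2]$. We put $V=\{g\in\Lambda\mid g(\infty)=0\}=s\Lambda$ and $V_{\mathbb Z}=V\cap\Lambda_{\mathbb Z}$. The $s_k^n$ with $n\ge1$ form a basis of $V$.
4. $\mathbb NE$ and $\mathbb R_+E$ are the additive monoid and the convex cone generated by a set $E$.

## 1. Reminders and weights

We first recall two classical theorems. We then define weights and give the construction that adds them.

### 1.1. Reminders

**Theorem 1.1** ([Ja1]; see [Ja2, Theorem 3]). *No chromatic polynomial has a root in $J$. If $G$ is nonempty and connected, then $P_G/T$ has no root in $(-\infty,1)$.*

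**Theorem 1.2** (Krivine [Kr]; see [Ma, Section 5.4]). *Let $\mathcal Q$ be a subset of a commutative $\mathbb R$-algebra $A$, containing $\mathbb R_+$ and stable under sums and products. Assume that for each $p\in A$ there is $n\in\mathbb N$ with $n+p\in\mathcal Q$. If $\chi(p)>0$ for every character $\chi:A\to\mathbb R$ that is nonnegative on $\mathcal Q$, then $p\in\mathcal Q$.*

The relation
$$s_k\big(1-(k-4)s\big)=s\tag{1}$$
shows that the real characters of $\Lambda$ are the evaluations at $\infty$ and at the points of $\mathbb R\setminus\{2,3,\dots\}$. By successive divisions, $A/B\in\Lambda_{\mathbb Z}$ whenever $A\in\mathbb Z[T]$, $B$ is 2-split and $\deg A\le\deg B$.

The *core* $\mathcal C^\circ$ of a convex cone $\mathcal C$ is the set of $c\in\mathcal C$ such that, for every $g$ in the ambient space, $nc+g\in\mathcal C$ for $n$ large. It satisfies $\mathcal C^\circ+\mathcal C\subseteq\mathcal C^\circ$, and it meets every finite-dimensional subspace in an open subset of that subspace. We shall also use the following fact.

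**(R)** If $E\subseteq\Lambda_{\mathbb Z}$ and $g\in\mathbb R_+E$ has rational coefficients, then a positive integer multiple of $g$ lies in $\mathbb NE$.

Indeed, $g$ is a nonnegative combination of linearly independent elements of $E$, and the coefficients are then rational.

### 1.2. Gadgets and weights

**Definition 1.3.** An *$m$-gadget* is a graph $H$ with two distinct *terminals* $u,w$ and a clique $Q$ of $m$ other vertices, the *background*, each adjacent to both terminals.

Fix a coloring of $Q\cup\{u,w\}$ with $T$ colors that is proper on the edges meeting $Q$. We denote the number of its proper extensions to $H$ by $A_H$ if $u$ and $w$ have the same color, and by $B_H$ otherwise. If $u$ and $w$ are not adjacent, then
$$A_H=P_{H/uw}/(T)_{m+1},\qquad B_H=P_{H+uw}/(T)_{m+2}$$
are monic integer polynomials of equal degree. We put $y_H=A_H/B_H$.

An *$m$-weight* is a function $y_H$, where $H$ is an $m$-gadget with non-adjacent terminals and $B_H$ is 2-split. The set of $m$-weights is denoted by $Y_m$, and we put
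$$S_m=\mathbb NY_m,\qquad M_m=\mathbb N\{y-1\mid y\in Y_m\}.$$
The unions over $m$ are denoted by $Y$, $S$ and $M$.

Enlarging the background shows that $Y_m\subseteq Y_{m+1}$. Gluing gadgets along their terminals and backgrounds shows that $Y_m$ is a multiplicative monoid, so $S_m$ is a semiring. Every weight belongs to $\Lambda_{\mathbb Z}$ and equals $1$ at $\infty$.

**Example.** A single vertex adjacent to $u$, $w$ and $k-2$ background vertices gives the weight $1+s_k$. Taking products,
$$\frac{T-j}{T-k}=1+(k-j)s_k\in Y\qquad(1\le j<k).\tag{2}$$
In particular, $Y$ generates $\Lambda_{\mathbb Z}$ as a group, and $M$ generates $V_{\mathbb Z}$.

**Lemma 1.4.** *If $y\in Y$ and $q\le1$, then $0\le y(q)\le1$.*

*Proof.* Write $y=y_H$ with $m\ge1$. As $B_H(0)\ne0$, the graph $H$ is connected. Gluing $n$ copies of $H$ gives a connected graph with chromatic polynomial $(T)_{m+1}B_H^n\,(y^n+T-m-1)$.

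Apply Theorem 1.1 to this graph and to $H/uw$. The functions $y$ and $y^n+T-m-1$ do not vanish on $(-\infty,1)$, so they keep the signs they have near $-\infty$. Hence $0<y(q)^n<m+1-q$ for $q<1$. Let $n\to\infty$, and use continuity at $q=1$. ∎

**Lemma 1.5.** *Let $g\in M_m$.*

1. *There is a split polynomial $D$ such that $D\cdot(T-m+g)$ is a chromatic polynomial.*
2. *Let $v,v'\in(Y_m-1)\cup\{-1\}$ and $\rho=T-m+g+v+v'$. If $\rho$ is a quotient of 2-split polynomials, then $1+vv'/\rho\in Y$.*

*Proof.* 1. Write $g=\sum_{i\in Q_1}(y_i-1)$. Take a clique $Q=Q_0\sqcup Q_1$ with $|Q_0|=m$, and a vertex $r$ adjacent to all of $Q_0$. For each $i\in Q_1$, attach a gadget of weight $y_i$ with terminals $r,i$ and background $Q_0$.

Fix the coloring of $Q$, and divide all counts by the product $D_0$ of the polynomials $B_H$ of these gadgets. A color of $r$ then contributes $0$ if it is used on $Q_0$, $y_i$ if it is the color of $i$, and $1$ otherwise. These contributions sum to $T-m+g$, so we take $D=(T)_{|Q|}D_0$.

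2. Add terminals $u,w$ adjacent to all of $Q$. Join them to $r$ by gadgets of weights $1+v$ and $1+v'$ with background $Q_0$, using an edge when $v$ or $v'$ is $-1$.

The sum of the contributions is $\rho$ if the terminals have different colors, and $\rho+vv'$ otherwise. The polynomial $B_H$ of the new gadget is $\rho$ times a 2-split polynomial, hence is 2-split. ∎

**Example.** For $m=4$ and $g=s_2$, we get $T-4+s_2=(T-3)^2/(T-2)$. This identity underlies Read's non-chordal graph with split chromatic polynomial; see [CM].

## 2. A positivity theorem

We study the cone $\mathcal C=\mathbb R_+(Y-1)\subseteq V$. We show that its core is nonempty and becomes stable under products after division by $s$. Theorem 1.2 can then be applied.

### 2.1. The core

**Lemma 2.1.** $s\in\mathcal C^\circ$.

*Proof.* Let $W$ be the subspace of those $g$ such that $g$ and $-g$ both belong to $\mathcal C+\mathbb Rs$. Each $s_k$ belongs to $\mathcal C$, so $s\in W$, and it suffices to prove that $W=V$.

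Let $k\ge4$. Take a path $u,r,r',w$, and join $r$ and $r'$ to subsets of the background of sizes $k-3$ and $k+1$ whose union has size $k+2$. For this gadget,
$$B_H=(T-k+2)(T-k-2)-(T-k-4)=(T-k)(T-k-1),\qquad A_H=B_H-1.$$
So $-s_ks_{k+1}=s_k-s_{k+1}\in\mathcal C$. By induction, $s_k\in W$ for all $k\ge4$.

By (2), $\mathcal C$ contains $(1+s_k)(1+2s_{k+1})-1=4s_{k+1}-s_k$. This gives $s_3\in W$, and then $s_2\in W$.

Finally, $\mathcal C$ contains $(1+s_k)^n-1$ and $(1+s_k)^n(1+2s_{k+1})-1$. Modulo the span of $s_{k+1},s_k,\dots,s_k^{n-1}$, these equal $s_k^n$ and $-s_k^n$. By induction on $n$, $s_k^n\in W$. ∎

**Lemma 2.2.** *Let $g_0\in\mathcal C^\circ\cap V_{\mathbb Z}$ and $g\in V_{\mathbb Z}$. There exist $m,n_0\in\mathbb N$ such that $ng_0+g\in M_m$ for all integers $n\ge n_0$.*

*Proof.* By (R), $g_1=Ng_0\in M$ for some $N\ge1$. Let $y\in Y$. By (R) again, $N'(ng_1-(y-1))\in M$ for some positive integers $n,N'$. Adding $(N'-1)(y-1)$ shows that $-(y-1)\in M-\mathbb Ng_1$.

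Hence $V_{\mathbb Z}=M-\mathbb Ng_1$. Apply this to the elements $g+ig_0$ for $0\le i<N$, and add multiples of $g_1$. ∎

### 2.2. The threshold

**Definition 2.3.** Let $X$ be the set of $q\in\mathbb R\setminus\{2,3,\dots\}$ such that $|y(q)|\le1$ for all $y\in Y$. By Lemma 1.4 and the weight $1+s_2$, we have $(-\infty,1]\subseteq X\subseteq(-\infty,3/2]$, and $X$ is closed. We put
$$t=\max X,\qquad I=\left[\frac1{t-4},\,0\right]\subseteq\left[-\frac25,\,0\right].$$
Thus $I$ is the set of values of $s$ for $T\in[-\infty,t]$. When we evaluate an element of $\mathbb R[s]$ on $I$, or on a neighborhood of $I$, the variable is $s$.

**Proposition 2.4.** *If $p\in\mathbb R[s]$ is positive on $I$, then $sp\in\mathcal C^\circ$.*

*Proof.* For $a\in\mathbb N$, put
$$\rho_a=s(1/s-a)^2=T-(2a+4)+a^2s.$$
This is a quotient of 2-split polynomials.

*First step.* Let $v,v'\in(Y-1)\cup\{-1\}$. We have $\rho_a=T-m+g+v+v'$, where
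$$m=2a+4+v(\infty)+v'(\infty),\qquad g=a^2s-(v-v(\infty))-(v'-v'(\infty)).$$
For $a$ large, $g\in M_m$ by Lemma 2.2. So $vv'/\rho_a\in\mathcal C$ by Lemma 1.5.

*Second step.* Let $g,g'\in\mathcal C^\circ$. We prove that $gg'/s\in\mathcal C^\circ$. On $(-\infty,1]$ we have $s<0$, and $g\le0$ by Lemma 1.4, so $\gamma=(g/s)(\infty)\ge0$. Write
$$(a-1/s)g=\big(ag-(g/s-\gamma)\big)+\gamma\cdot(-1).$$
As $g\in\mathcal C^\circ$, for all large $a$ this belongs to the cone generated by one fixed finite subset of $(Y-1)\cup\{-1\}$. The same holds for $g'$. By the first step,
$$gg'/s=(a-1/s)g\cdot(a-1/s)g'/\rho_a\in\mathcal C.$$
Now write $g=g''+\eta s$ with $g''\in\mathcal C^\circ$ and $\eta>0$. Then $gg'/s=g''g'/s+\eta g'\in\mathcal C^\circ$.

*Last step.* By Lemma 2.1 and the second step, $\mathcal Q=\{h\in\Lambda\mid sh\in\mathcal C^\circ\}\cup\{0\}$ satisfies the hypotheses of Theorem 1.2.

Suppose that evaluation at a finite point $q$ is nonnegative on $\mathcal Q$. For $y\in Y$ and $\eta>0$ we have $(y-1)/s+\eta\in\mathcal Q$, so $(q-4)(y(q)-1)\ge0$. Taking $y=1+s_k$ with $k>q$ gives $q<4$. Therefore $y(q)\le1$ for all $y\in Y$. Applying this to $y^2$, we obtain $q\in X$.

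So every character that is nonnegative on $\mathcal Q$ sends $s$ into $I$, and $p\in\mathcal Q$. ∎

**Corollary 2.5.** *Let $f\in\mathbb Z[T]$ be monic, with no root in $(-\infty,t]$. Then $Df$ is a chromatic polynomial for some split $D$.*

*Proof.* The polynomial $p=s^{\deg f}f=1+p_1s+\cdots$ belongs to $\mathbb Z[s]$ and is positive on $I$. We have
$$p\rho_a=T-(2a+4-p_1)+a^2sp+ag'+g'',$$
where $g'=2(1-p)$ and $g''=(p-1)/s-p_1$ belong to $V_{\mathbb Z}$. By Proposition 2.4 and Lemma 2.2, there exist $m,n_0$ such that, for $a$ large,
$$a^2sp+ag'+g''=a(n_0sp+g')+\big((a^2-an_0)sp+g''\big)\in M_m.$$
For $a$ large we also have $2a+4-p_1\ge m$. By Lemma 1.5, $p\rho_a$ times a split polynomial is chromatic. A disjoint union with complete graphs clears the powers of $T-4$ in the denominator of $p\rho_a/f$. ∎

## 3. Quantitative positivity

Lemma 2.2 concerns one element at a time. We shall need a statement for polynomials of growing degree, with a fixed background and with control of the number of weights. Since a sum of $n$ weights equals $n$ at $\infty$, we work in $S_m$ and in the cone $\mathcal D=\mathbb R_+Y\subseteq\Lambda$.

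### 3.1. Absorbing negative monomials

**Lemma 3.1.** *We have $e\in\mathcal D^\circ$. For each $g\in\Lambda_{\mathbb Z}$, there is $n\in\mathbb N$ with $ne+g\in S$.*

*Proof.* Let $g\in\Lambda$. By Lemma 2.1, $g+n_0s+c\in\mathcal D$ for some real $n_0,c$. For $n$ large, $ne-n_0s-c$ is a nonnegative combination of the weights $1$ and $1+2s$. This proves the first claim.

For $y\in Y$, (R) gives $N(ne-y)\in S$ for some positive integers $n,N$, hence $Nne-y\in S$. The second claim follows, as $Y$ generates $\Lambda_{\mathbb Z}$ as a group. ∎

**Lemma 3.2.** *Let $y_1,\dots,y_l\in Y$ and $\lambda>1$. There exist $K,m$ such that, for all $\nu\in\mathbb N^l$ and all integers $n\ge K\lambda^{|\nu|}$, both $y^\nu=\prod_i y_i^{\nu_i}$ and $ne-y^\nu$ belong to $S_m$.*

*Proof.* Decreasing $\lambda$, we assume that $\lambda=N'/N$ is rational.

*First step.* We show that for $y\in Y$ there is $h\in\mathcal D$ with $(\lambda-y)h\in\mathcal D^\circ$. The fixed point argument is that of Krein and Rutman [KR].

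Suppose the contrary. By the Hahn–Banach theorem, there is a linear form $\ell$ on $\Lambda$ such that
$$\ell(e)=1,\qquad \ell(h)\ge0\quad\text{and}\quad\ell(yh)\ge\lambda\ell(h)\quad\text{for all }h\in\mathcal D.$$
These forms make up a convex set. It is compact for pointwise convergence, because $e\in\mathcal D^\circ$. The continuous map $\ell\mapsto\ell((1+e)\,\cdot\,)/\ell((1+e)e)$ preserves this set, so it has a fixed point $\ell$ by the Schauder–Tychonoff theorem.

This $\ell$ vanishes on an ideal $(s-c)\Lambda$ with $c\in\mathbb R$. By (1), this ideal has codimension at most one. So $\ell$ is a positive multiple of the evaluation at some point $q$. Then $y(q)\ge\lambda$, so $q\ne\infty$. All the weights $(T-1)/(T-k)$ are nonnegative at $q$, so $q\le1$. This contradicts Lemma 1.4.

*Second step.* Such an $h$ lies in $\mathcal D^\circ$, as $\lambda h=(\lambda-y)h+yh$. Both core conditions are open in finite dimension, so we may take $h$ rational. By (R), after multiplying $h$ by an integer, we have $h-1\in S$ and $(N'-Ny)h\in S$.

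Choose such an element for each $y_i$, and let $h$ now be their product. Write $g\preccurlyeq g'$ for $g'-g\in S_m$. For suitable $m$ and $n_0$, the elements $e$ and $y_i$ belong to $Y_m$, and
$$1\preccurlyeq h\preccurlyeq n_0e,\qquad Ny_ih\preccurlyeq N'h.$$
If $y^\nu h\preccurlyeq nh$, then
$$y_iy^\nu h\preccurlyeq ny_ih\preccurlyeq\lceil n/N\rceil N'h,\qquad \lceil n/N\rceil N'\le\lambda n+N'.$$
By induction, $y^\nu\preccurlyeq y^\nu h\preccurlyeq n_\nu h\preccurlyeq n_\nu n_0e$, with integers $n_\nu=O(\lambda^{|\nu|})$. ∎

### 3.2. Integer polynomials of large degree

**Proposition 3.3.** *Let $\Omega\subseteq\mathbb C$ be a bounded open neighborhood of $I$, and let $\varepsilon>0$. There exist $K\ge1$ and $m$ such that $ne+g\in S_m$ for every $g\in\mathbb Z[s]$ and every integer*
$$n\ge K\Big(\sup_\Omega|g|+\exp(\varepsilon\deg g)\Big).$$

*Proof. First step.* On $\Lambda\otimes\mathbb C$, define
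$$\|g\|=\inf\Big\{\sum|c_y|\ \Big|\ g=\sum_{y\in Y}c_yy\Big\},$$
the sums being finite. This is a submultiplicative seminorm with $\|1\|=1$. Let $\chi$ be a character of the associated Banach algebra, and put $c=\chi(s)$. Since $|\chi(y)|\le1$ for all $y\in Y$, we have $\operatorname{Re}\chi\le0$ on $\mathcal C$.

Suppose that $c\notin I$. For $N$ large, the real polynomial $p=c+\bar c-s+N(s-c)(s-\bar c)$ is positive on $I$, and $\chi(sp)=|c|^2>0$. This contradicts Proposition 2.4. So the spectrum of $s$ is contained in $I$.

Choose a nonconstant $z\in\mathbb R[s]$ such that $|z|<1$ on $I$, $\{|z|\le1\}\subseteq\Omega$, and $z$ has no critical value of modulus $1$. A suitable scalar multiple of a Chebyshev polynomial of $I$ of large degree has these properties.

By the spectral radius formula, after replacing $z$ by a power, $\|z\|<1/4$. Taking real parts, we can write $z=Z(y_1,\dots,y_l)$, where the $y_i$ are weights, $y_1=e$, and the absolute values of the coefficients of $Z\in\mathbb R[\xi_1,\dots,\xi_l]$ sum to at most $1/4$.

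*Second step.* We expand $g$ in powers of $z$, as in a Jacobi series [Wa]:
$$g=\sum_{i<\deg z}s^ig_i(z),$$
with real polynomials $g_i$. For $|\zeta|=1$, the polynomial $\sum_i g_i(\zeta)s^i$ interpolates $g$ at the roots of $z-\zeta$, which are simple and lie in $\Omega$. By compactness of the circle and Cauchy's inequalities, all coefficients of the $g_i$ are $O(\sup_\Omega|g|)$. Here and below, the constants do not depend on $g$.

The polynomials
$$G_0=g(\xi_1-1),\qquad G=\sum_i(\xi_1-1)^ig_i(Z)$$
both take the value $g$ at $(y_1,\dots,y_l)$. They have degree at most $d=\kappa(1+\deg g)$, for a constant $\kappa$.

For $\lambda>1$, put $|G|_\lambda=\sum_\nu|G_\nu|\lambda^{|\nu|}$, where the $G_\nu$ are the coefficients of $G$. This norm is submultiplicative. Fix $\lambda$ so close to $1$ that $|Z|_\lambda\le1/2$ and $\lambda^\kappa<\exp\varepsilon$. Then $|G|_\lambda=O(\sup_\Omega|g|)$.

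*Last step.* The ideal of relations among $y_1,\dots,y_l$ is defined over $\mathbb Q$. Let $R_1,\dots,R_k$ be a Gröbner basis of it, with integer coefficients, for a monomial order refining the degree. Then $G_0-G=\sum_iE_iR_i$ with real polynomials $E_i$ and $\deg E_iR_i\le d$.

Let $\lfloor E_i\rfloor$ be obtained by rounding down each coefficient. The polynomial
$$G_1=G_0-\sum_i\lfloor E_i\rfloor R_i=G+\sum_i\big(E_i-\lfloor E_i\rfloor\big)R_i$$
has integer coefficients and takes the value $g$ at $(y_1,\dots,y_l)$. Moreover,
$$|G_1|_\lambda\le|G|_\lambda+O\big((d+1)^l\lambda^d\big)=O\Big(\sup_\Omega|g|+\exp(\varepsilon\deg g)\Big).$$
Apply Lemma 3.2 to the monomials of $G_1$. ∎

## 4. The value of the threshold

We prove that $t\le32/27$. Above $32/27$, series-parallel graphs give functions $y_H$ larger than $1$, but their denominators need not be split. We insert such a graph in a larger gadget whose denominator is split.

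### 4.1. A series-parallel gadget

The series and parallel rules below, and the iteration producing $32/27$, come from [Ja1, Th, So, JS]. We also need to avoid poles and to control an ideal of $\mathbb Z[T]$.

**Lemma 4.1.** *Let $q\in(32/27,3/2]$. There is a $0$-gadget $H$ with non-adjacent terminals such that:*

1. *$y_H(q)>1$.*
2. *$B_H$ has no root in $(-\infty,q]$.*
3. *The ideal $(A_H,B_H)$ of $\mathbb Z[T]$ contains a 2-split polynomial.*

*Proof.* 1. For a $0$-gadget, put $y=A/B$ and $x=(A+(T-1)B)/(A-B)$, so that $(x-1)(y-1)=T$. Placing two copies in parallel squares $A$ and $B$. Placing two copies in series squares $A-B$ and $A+(T-1)B$. Consider the recursion
$$\omega_{j+1}=\frac{\omega_j^2+T-1}{1-\omega_j^2}.$$
If $y=-\omega_j$, parallel doubling gives $x=-\omega_{j+1}$. If $x=-\omega_j$, series doubling gives $y=-\omega_{j+1}$.

At $T=q$, as long as $0\le\omega_j<1$,
$$\omega_{j+1}-\omega_j=\frac{q-(1-\omega_j)(1+\omega_j)^2}{1-\omega_j^2}\ge q-\frac{32}{27}.$$
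Starting from $\omega_0=0$, there is therefore a first index $n$ with $\omega_n\ge1$. By continuity and strict monotonicity, every small enough $\omega_0>0$ gives $\omega_j<1$ for $j<n$, and $\omega_n>1$.

We choose the initial gadget according to the parity of $n$, with $k$ large.

- If $n$ is even, take the complete graph on $k+1$ vertices minus the edge $uw$. Then $B=(T-2)\cdots(T-k)$ and $y=-\omega_0$, with $\omega_0=(T-1)/(k-T)$.
- If $n$ is odd, take a path of odd length $k$. Then $A-B=-1$, $B=((T-1)^k+1)/T$ and $x=-\omega_0$, with $\omega_0=(T-1)^k$.

After $n$ alternating doublings, $y=-\omega_n$. One more parallel doubling gives a gadget $H$ with $y_H(q)=\omega_n(q)^2>1$.

2. On $[1,q]$, the functions $\omega_j$ with $j<n$ are nonnegative and increasing, hence less than $1$. The initial $B$ does not vanish on $[1,q]$. A parallel doubling replaces $B$ by $B^2$. A series doubling replaces it by
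$$B^2(y-1)^2(x^2-1)/T=TB^2\,\frac{x+1}{x-1},$$
where $x=-\omega_j\in(-1,0]$. So $B_H$ does not vanish on $[1,q]$. Theorem 1.1 applied to $H+uw$ covers $(-\infty,1)$.

3. The initial ideal $\mathfrak a=(A,B)$ contains a split polynomial. After a parallel doubling the new ideal contains $\mathfrak a^3$, and after a series doubling it contains $T^3\mathfrak a^3$. So $(A_H,B_H)$ contains a split polynomial.

Write this polynomial as $D_0D_1$, where $D_0$ is the monic gcd of $A_H$ and $B_H$. By item 2, $D_0$ is 2-split. The ideal contains $ND_0$ for some integer $N\ge2$, so it contains the 2-split polynomial $D_0(T)D_1(T-N)$. ∎

### 4.2. Cancelling the denominator

**Proposition 4.2.** $t\le32/27$.

*Proof.* Suppose that $t>32/27$, and let $H$ be given by Lemma 4.1 for $q=t$. We construct a weight whose value at $t$ exceeds $1$, contradicting $t\in X$.

Let $d=\deg B_H$, and let $D$ be a 2-split polynomial in $(A_H,B_H)$. Define elements of $\mathbb Z[s]$ by
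$$b=s^dB_H,\qquad c=s^d(A_H-B_H),\qquad\pi=s^{\deg D}D.$$
Then $b$ and $\pi$ have constant term $1$ and are positive on $I$. Moreover, $\pi=\alpha b+\beta c$ for some $\alpha,\beta\in\mathbb Z[s,s^{-1}]$.

Put $\Theta=\pi/b$, and choose an integer $\mu\ge3$ such that $\mu\Theta>2$ on $I$. For a large integer $a$, put
$$\sigma=s\Big(\frac1s-a\Big)\Big(\frac1s-\mu a\Big)=\frac1s-(\mu+1)a+\mu a^2s,\qquad L=\frac1s-a^2,\qquad U_*=e-\mu s\Theta.$$

Choose two ellipses with foci at the endpoints of $I$, such that the closed region bounded by the larger lies in $\{|s|<1/2\}$ and contains no zero of $b$. Let $\Omega$ be the interior of the smaller. We use Bernstein's theorem [Wa]: a function holomorphic near the larger region, and real on the real axis, is approximated on $\Omega$ by real polynomials of degree $n$ with error $O(\theta^n)$, where $\theta<1$ depends only on the ellipses.

Put $\kappa=3/\log(1/\theta)$. Let $K,m$ be given by Proposition 3.3 for $\Omega$ and $\varepsilon=1/\kappa$, and put $\delta=1/(4K)$. All implied constants below are independent of $a$.

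*First step.* For $a$ large, we find $F,U\in\mathbb Z[s,s^{-1}]$ of degree at most $\kappa\log a$ such that
$$bF+cU=\pi\sigma,\qquad|U-U_*|\le\delta|s|^2\ \text{ on }\Omega\setminus\{0\}.\tag{3}$$
Consider
$$\Phi=(U_*-\beta\sigma)/b=\Phi_0+a\Phi_1+a^2\Phi_2.$$
The $\Phi_i$ are fixed rational functions, whose only possible pole in the larger region is $0$. Their Laurent coefficients at $0$ are integers, since $b$ has constant term $1$.

Fix $j\ge2$, and remove from each $\Phi_i$ its Laurent terms of order less than $j$. What remains of $\Phi$ is $s^j$ times a holomorphic function. This function is approximated within $1$ on $\Omega$ by a real polynomial of degree at most $\frac23\kappa\log a+O(1)$. Rounding the coefficients of this polynomial changes it by at most $2$ on $\Omega$.

We obtain $R\in\mathbb Z[s,s^{-1}]$ with $|R-\Phi|\le3|s|^j$ on $\Omega\setminus\{0\}$. Put
$$U=\beta\sigma+bR,\qquad F=\alpha\sigma-cR.$$
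Then $bF+cU=\pi\sigma$ and $U-U_*=b(R-\Phi)$. So (3) holds if $j$ is large enough, independently of $a$.

*Second step.* By (3), $U$ is a polynomial of the form $1+(1-\mu)s+\cdots$, and $U$ and $(U-1)/s$ are $O(1)$ on $\Omega$. As $F=\Theta\sigma-cU/b$, the element $F-1/s$ is also a polynomial. It equals $\mu a^2s\Theta+O(a)$ on $\Omega$, and its constant term is $-(\mu+1)a+O(1)$.

Define $\varphi=L(U-1)$ and $\psi=F-LU$, which both belong to $\mathbb Z[s]$. On $\Omega$,
$$\psi=a^2e+a^2(U-U_*)+O(a),\qquad\varphi=a^2s(\mu\Theta-1)-a^2(U-U_*)+O(1).$$
Their constant terms are $\psi_0=a^2-(\mu+1)a+O(1)$ and $\varphi_0=1-\mu$.

Choose a fixed $p\in\mathbb Q[s]$, positive on $I$, with $|\mu\Theta-2-p|\le\delta$ on $\Omega$. By Proposition 2.4 and (R), after increasing $m$, we have $a^2sp\in M_m\cap\mathbb Z[s]$ for all multiples $a$ of a fixed positive integer. We restrict $a$ to these multiples. Then
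$$\psi-1=a^2e+g_1,\qquad\varphi-a^2sp=a^2s+g_2,$$
where $g_1,g_2\in\mathbb Z[s]$ satisfy
$$\sup_\Omega|g_i|+\exp(\varepsilon\deg g_i)\le2\delta a^2+O(a)\le a^2/K$$
for $a$ large. By Proposition 3.3, $a^2e+g_1$ and $a^2e+g_2$ belong to $S_m$.

Subtracting from an element of $S_m$ its value at $T=\infty$ gives an element of $M_m$. There are therefore finite families of $m$-weights such that
$$\psi=1+\sum_{i\in Q_1}y_i,\qquad\varphi=1-\mu+\sum_{i\in Q_2}(y_i-1),\qquad|Q_1|=\psi_0-1.\tag{4}$$

*Last step.* Take a background $Q=Q_0\sqcup Q_1\sqcup Q_2\sqcup Q_3$, where
$$|Q_0|=a^2+3-|Q_1|=(\mu+1)a+O(1)\ge m,\qquad|Q_3|=\mu-2.$$
Add terminals $u,w$ adjacent to all of $Q$, and two further vertices $r,r'$, attached as follows.

- $r'$ is adjacent to $w$ and to all of $Q_0\cup Q_1$.
- $r$ is adjacent to $u$ and to all of $Q_0\cup Q_3$.
- $r$ is joined to each $i\in Q_1\cup Q_2$ by a gadget of weight $y_i$ with background $Q_0$.
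- $r$ and $r'$ are the terminals of a copy of $H$.

Fix the colors of $Q\cup\{u,w\}$. Divide all counts by the product of the 2-split denominators of the gadgets of weights $y_i$. Each color of $r$ then has a contribution, as in Lemma 1.5. The vertex $r'$ has $T-1-(a^2+3)=L$ available colors.

Suppose first that $u$ and $w$ have different colors. By (4), the contributions for $r$ of the colors available to $r'$ sum to
$$L-1-|Q_3|+\sum_{i\in Q_2}(y_i-1)=L+\varphi=LU.$$
The contributions of the other colors sum to $\psi$, so the total is $F$. The normalized number of extensions is therefore
$$B_H\,FL+(A_H-B_H)\,LU=s^{-d}L(bF+cU)=s^{-d}L\pi\sigma.$$
This is a quotient of 2-split polynomials, so the new gadget defines a weight.

If $u$ and $w$ have the same color, then $L$ and $F$ are unchanged, and $LU$ is replaced by $LU+1$. The weight is thus
$$1+\frac{c}{L\pi\sigma}.$$
At $T=t$ we have $L<0$, $\sigma<0$, $\pi>0$ and $c=b(y_H-1)>0$. So this weight exceeds $1$ at $t$, a contradiction. ∎

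### 4.3. Proof of Theorem A

$3\Longrightarrow1$. This follows from Theorem 1.1.

$1\Longrightarrow2$. Remove from $f$ its factors $T$ and $T-1$. By Proposition 4.2, Corollary 2.5 applies to what remains. A disjoint union with isolated vertices and edges restores these factors.

$2\Longrightarrow3$. For $n$ large, $(T)_n^{\,n}/D=\prod_{k<n}(T-k)^{n_k}$ with all $n_k\ge1$. Start from a clique on $n$ vertices and, for each $k<n$, add $n_k-1$ vertices, each adjacent to $k$ vertices of the clique. This graph has chromatic polynomial $(T)_n^{\,n}/D$. Take its disjoint union with a graph whose chromatic polynomial is $Df$. ∎

## 5. Consequences

We first give applications to graphs, and then return to CTBs.

### 5.1. Splitting fields and matroids

*Proof of Corollary B.* The extension is the splitting field of a monic $f\in\mathbb Z[T]$. For $n$ large, $f(T-n)$ has no root in $J$. The chromatic polynomial $D\cdot f(T-n)$ given by Theorem A has the same splitting field as $f$. ∎

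**Corollary 5.1.** *The characteristic polynomial of a loopless matroid becomes the chromatic polynomial of a graph after multiplication by a split polynomial. This applies in particular to flow polynomials of bridgeless graphs.*

*Proof.* Such a polynomial is monic with integer coefficients, and has no root in $J$ by [EHJ]. ∎

**Remark.** Forgetting the cofactor, Theorem A implies the $\alpha+n$ and $n\alpha$ conjectures of [CM]: every algebraic integer has a natural translate that is a chromatic root, and positive integer multiples of chromatic roots are chromatic roots. Apply it to $f(T-n)$ and to $n^{\deg f}f(T/n)$, where $f$ is the minimal polynomial.

### 5.2. Proof of Theorem C

We use the following results of [Fo].

- Graphs and hypergraphs, with the restriction coproduct, form non-degenerate cocommutative CTBs, and graphs satisfy the alternating sign condition. For a hypergraph, $\phi_+$ counts the colorings with no monochromatic hyperedge of size at least $2$ (Proposition 3.5.6).
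- Pairs consisting of a hypergraph and a poset on the same set form a CTB. For these, $\phi_+$ counts the colorings that are, in addition, strictly increasing on the poset (Propositions 5.1.2 and 5.1.3).
- In a non-degenerate cocommutative CTB, $\phi_+(b)$ is monic with integer coefficients (Proposition 7.1.1). Under the alternating sign condition, it is the chromatic polynomial of a graph (Theorem 7.2.30).

Together with Theorem A, they give item 3 and the necessity in item 2.

*Sufficiency in item 2.* Allow hyperedges in gadgets; the construction of Lemma 1.5(1) is unchanged. A vertex $r$ adjacent to four background vertices, together with the hyperedge $\{u,w,r\}$, gives the weight $1-s$. By Lemma 2.2 with $g_0=s$, every $g\in V_{\mathbb Z}$ is now a sum of elements $y_i-1$.

Let $f\in\mathbb Z[T]$ be monic, and put $p=s^{\deg f}f=1+p_1s+\cdots$. Then
$$p\,(1/s-a)=T-(a+4-p_1)+a(1-p)+\big((p-1)/s-p_1\big).$$
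The last two terms are sums of elements $y_i-1$ with a background size independent of $a$. For $a$ large, we conclude as in Corollary 2.5.

*Item 1.* Rescale $f$ to a polynomial of $\mathbb Z[T]$ with leading coefficient $\ell>0$. Infinitely many primes split completely in its splitting field. So there is a prime $p>\ell$ such that $f=\ell D_0+pf_1$, with $D_0$ 2-split, $f_1\in\mathbb Z[T]$ and $\deg f_1<\deg D_0$. For a large integer $a\equiv-1\pmod p$,
$$\frac{(T-a)f}{pD_0}=\frac\ell p(T+1)-\frac{\ell(a+1)}p+\frac{(T-a)f_1}{D_0}=\frac\ell p(T+1)-1-k+g,$$
with $k\in\mathbb N$ and $g\in V_{\mathbb Z}$. Write $g=\sum_{i=1}^n(y_i-1)$ with hypergraph weights.

For $\nu$ large, put $N=p\nu-1$ and $j=\ell\nu$. Take a clique whose vertices are ordered as a chain $c_1<\dots<c_N$, and a vertex $r<c_j$ adjacent to $c_j,\dots,c_N$. Among $c_1,\dots,c_{j-1}$, join $k$ vertices to $r$ by edges. Join $n$ others to $r$ by gadgets of weights $y_i$, with background $\{c_j,\dots,c_N\}$. The inner vertices of the gadgets are incomparable with all other vertices.

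Once the chain is colored, the contributions of the colors of $r$ sum to $\gamma-1-k+g$, where $\gamma$ is the color of $c_j$. Over the $\binom TN$ increasing colorings of the chain, the mean of $\gamma$ is
$$\frac{j(T+1)}{N+1}=\frac\ell p(T+1).$$
So the invariant of this object is $\binom TN(T-a)f/(pD_0)$ times a split polynomial. A disjoint union with complete graphs clears $D_0$. ∎

**Remark.** Our proof gives no explicit bound on $n$ in Theorem A, and does not determine which split cofactors are possible for a given $f$. We also leave open the corresponding classification for posets, and for CTBs satisfying the reciprocity principle of [Fo].
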